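\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Sharp decay thresholds in every dimension]{Sharp decay thresholds for embedded eigenvalues of discrete Schr\"odinger operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Delta$ be the adjacency operator of $\Z^d$, $d\ge2$, and let $V$ be a decaying complex potential. For every $\lambda\in(-2d,2d)$ we find the rate of decay of $V$ at which $\lambda$ can become an eigenvalue of $\Delta+V$. If $\lambda$ lies strictly between consecutive critical values $\lambda_-<\lambda_+$ of the symbol of $\Delta$, then $\lambda$ is not an eigenvalue when
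$\limsup|n||V(n)|<\frac12\sqrt{(\lambda-\lambda_-)(\lambda_+-\lambda)}$, and it is an eigenvalue for some $V$ attaining equality. The absence statement allows an additional long-range potential. At the interior critical values the threshold is $|n|^{-2}$, and on $\Z^2$ we find the exact constant there too. Ganguly and Liu had found the two powers on $\Z^2$, with a loss of $|n|^{-\varepsilon}$. The proofs use a Carleman estimate that remains valid at saddle points of the symbol, and the convexity of the set of exponential decay rates of an eigenfunction.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq2$. We consider $\Delta+V$ on $\ell^2(\Z^d)$, where $V:\Z^d\to\C$ tends to zero at infinity and
\[
(\Delta u)(n)=\sum_{j=1}^d\bigl(u(n+e_j)+u(n-e_j)\bigr).
\]
For a fixed energy $\lambda$, the operator $P=\Delta-\lambda$ is the Fourier multiplier with symbol
\[
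p(\xi)=2\sum_{j=1}^d\cos\xi_j-\lambda,\qquad \xi\in\T^d=(\R/2\pi\Z)^d .
\]
The spectrum of $\Delta$ is $[-2d,2d]$. We call $\lambda\in(-2d,2d)$ \emph{critical} if $\lambda\in2d+4\Z$, so that the Fermi surface $\{p=0\}$ contains saddle points of $p$. Otherwise we call it \emph{regular}. A regular energy lies between two consecutive points $\lambda_-<\lambda_+$ of $2d+4\Z$, and we put
\[
A(\lambda)=\tfrac12\sqrt{(\lambda-\lambda_-)(\lambda_+-\lambda)}.
\]
We write $|n|$ for the Euclidean norm, $\jb n=(1+|n|^2)^{1/2}$, and
\[
[V]_\nu=\limsup_{|n|\to\infty}|n|^\nu|V(n)|.
\]

Ganguly and Liu \cite{GL} recently proved that on $\Z^2$ a regular energy is not an eigenvalue if $V=O(|n|^{-1-\varepsilon})$, and that the critical energy $0$ is not an eigenvalue if $V=O(|n|^{-2-\varepsilon})$. They also showed that both statements fail for $\varepsilon=0$. Here we treat every dimension and every interior energy, and we remove the $\varepsilon$. We also find the exact constant, for complex potentials, at all regular energies and at the critical energy of $\Z^2$. Table~\ref{tab} lists the results.

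\begin{table}[htbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lll@{}}
\toprule
Energy & Never an eigenvalue if & An eigenvalue for some\\
\midrule
critical, $d=2$ & $[V]_2<A_*$, see \eqref{eq:Astar} & real $V$ with $[V]_2=A_*$\\
critical, $d\ge3$ & $[V]_2<c_d$, where $c_d>0$ & real $V$ with $[V]_2<\infty$\\
regular, $d\ge2$ & $[V]_1<A(\lambda)$ & complex $V$ with $[V]_1=A(\lambda)$;\\
 & & real $V$ with $[V]_1<\infty$\\
\bottomrule
\end{tabular}
\medskip
\caption{Decay thresholds inside the spectrum.}\label{tab}
\end{table}

The edges $\pm2d$ are omitted because finitely supported potentials already create eigenvalues there \cite{GL}. We do not determine the best value of $c_d$ for $d\geq3$, nor the best constant at regular energies when $V$ is required to be real. The latter depends on arithmetic properties of the energy even in one dimension \cite{Liu21,CLL}.

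On $\R^d$, Kato \cite{Kato} excluded positive eigenvalues for $V=o(|x|^{-1})$, and Agmon \cite{Agmon} and Simon \cite{Simon} added long-range potentials. Froese and Herbst \cite{FH} gave a proof by commutators, in which an eigenfunction is shown to decay faster than every exponential and then to vanish. Herbst and Skibsted \cite{HS1,HS2} studied general elliptic symbols. In that setting the process can stop at a finite exponential rate, and they found algebraic equations that such a rate must satisfy.

On $\Z^d$ with $d\ge3$, absence of embedded eigenvalues was known for finitely supported potentials \cite{IM} and under exponential or faster decay \cite{AIM,Liu22,LMT}. For $d=3$, Chen, Huang and Yao \cite{CHY} assume it in their time-decay estimates and record the case of polynomial decay as open. Our results show that their assumption always holds, and that the eigenvalue case in their classification of the interior thresholds does not occur. Mandich \cite{Man} carried the method of \cite{FH} to the lattice. For $d\geq2$ he obtained decay like $\exp(-|n|^\gamma)$, $\gamma<2/3$, at energies where a Mourre estimate holds, and he suggested that a lattice form of the Kato--Agmon--Simon theorem should be true. Theorem~\ref{thm:reg} is such a result at regular energies. Its condition \eqref{eq:W} is the isotropic, and somewhat stronger, form of the condition he proposed.

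\section{Main results}

\subsection{Critical energies}

\begin{theorem}\label{thm:crit}
For each $d\ge2$ there is $c_d>0$ such that, if $V:\Z^d\to\C$ satisfies $[V]_2<c_d$, then no critical energy is an eigenvalue of $\Delta+V$.
\end{theorem}

On $\Z^2$ the best constant is
\begin{equation}\label{eq:Astar}
A_*=\inf_{0\neq h\in H^1_0(0,\pi/2)}
\frac{\int_0^{\pi/2}(|h'|^2-|h|^2)\,d\theta}{\int_0^{\pi/2}|h|^2(\sin2\theta)^{-1}\,d\theta}.
\end{equation}
This number is positive, and the choice $h=\sin2\theta$ gives $A_*\le3\pi/4$.

\begin{theorem}\label{thm:plane}
Let $d=2$. If $V:\Z^2\to\C$ satisfies $[V]_2<A_*$, then $0$ is not an eigenvalue of $\Delta+V$. There is a real $V$ with $[V]_2=A_*$ for which $0$ is an eigenvalue.
\end{theorem}

\subsection{Regular energies}

We call $W:\Z^d\to\R$ \emph{long-range} if, as $|n|\to\infty$,
\begin{equation}\label{eq:W}
W(n)\to0,\qquad |n|\,|W(n+e_j)-W(n)|\to0\quad(1\le j\le d).
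\end{equation}
The following is our main theorem.

\begin{theorem}\label{thm:reg}
Let $d\ge2$, let $\lambda$ be regular, and let $W$ be long-range. If $V:\Z^d\to\C$ satisfies $[V]_1<A(\lambda)$, then $\lambda$ is not an eigenvalue of $\Delta+W+V$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
For every $d\geq2$ and every regular $\lambda$, there is $V:\Z^d\to\C$ with $[V]_1=A(\lambda)$ such that $\lambda$ is an eigenvalue of $\Delta+V$.
\end{theorem}

From now on $\nu=1$ if $\lambda$ is regular and $\nu=2$ if $\lambda$ is critical. The examples of \cite{GL} extend directly to $\Z^d$ and show that the powers are sharp for real potentials too.

\begin{proposition}\label{prop:real}
Every $\lambda\in(-2d,2d)$ is an eigenvalue of $\Delta+V$ for some real $V$ with $[V]_\nu<\infty$.
\end{proposition}

The constant $A(\lambda)$ is half the smallest group velocity on the Fermi surface:
\begin{equation}\label{eq:velocity}
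2A(\lambda)=\min_{p(\xi)=0}|\nabla p(\xi)|.
\end{equation}
Indeed, with $c_j=\cos\xi_j$, the function $|\nabla p|^2=4\sum(1-c_j^2)$ is concave on the polytope $\{c\in[-1,1]^d:2\sum c_j=\lambda\}$. It is therefore minimized at a vertex, where all coordinates but one are $\pm1$. After a permutation, every vertex gives a representation
\begin{equation}\label{eq:vertex}
\lambda=2\cos\kappa+2\sum_{j\ge2}\epsilon_j,\qquad \kappa\in(0,\pi),\quad\epsilon_j=\pm1.
\end{equation}
Then $\lambda_\pm=\pm2+2\sum_{j\geq2}\epsilon_j$ and $|\nabla p|=2\sin\kappa=2A(\lambda)$.

\subsection{Carleman estimate and exponentially decaying solutions}

Two ingredients of the proofs can be stated separately. Let $\norm{\cdot}$ be the $\ell^2$ norm. Put $H_0=P+W$, where $W$ is long-range if $\lambda$ is regular and $W=0$ if $\lambda$ is critical.

\begin{theorem}\label{thm:carleman}
Let $\lambda\in(-2d,2d)$. There are $B,C,k_0\ge1$ such that, for all real $k\ge k_0$ and all finitely supported $f$,
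\begin{equation}\label{eq:carleman}
k^{\nu/2}\norm{R^{k-\nu}f}\le C\norm{R^kH_0f}+C(3Bk)^k\norm f,
\qquad R(n)=\sqrt{(Bk)^2+|n|^2}.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:vanish}
Let $\lambda\in[-2d,2d]$, let $W$ be long-range, and let $V=o(|n|^{-1/2})$. If $(\Delta+W+V)u=\lambda u$ and $e^{a|n|}u\in\ell^2(\Z^d)$ for some $a>0$, then $u=0$.
\end{theorem}

\subsection{Overview of the proofs}

As in \cite{FH,GL}, we improve the decay of an eigenfunction $u$ in stages. First we show that $u$ decays faster than every power. Only this step uses the size of $[V]_\nu$. At regular energies it rests on a weighted form of the lattice Mourre commutator \cite{BS}.

Next, Theorem~\ref{thm:carleman} gives decay at some exponential rate. The idea of obtaining this from polynomial estimates that are uniform in $k$ is taken from \cite{GL}, where an estimate of the type \eqref{eq:carleman} is proved for $d=2$ and regular $\lambda$. At a critical energy the Poisson bracket behind the estimate can degenerate. We recover positivity from the uncertainty principle, using that the critical points are saddles.

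The last step is Theorem~\ref{thm:vanish}. Following Herbst and Skibsted \cite{HS2}, we consider the convex set of $\eta$ with $e^{\eta\cdot n}u\in\ell^2$, whose boundary must satisfy algebraic equations. We show that near a coordinate axis these equations describe finitely many hypersurfaces, each of which bends the wrong way in at least one direction. The convex set therefore contains the whole axis, and this forces $u=0$. No estimate at an endpoint rate, as in \cite{GL}, is needed.

The eigenfunction in Theorem~\ref{thm:sharp} is a beam moving at the minimal group velocity. Its transverse profile is a solution of the free Schr\"odinger equation that has no zeros. Theorem~\ref{thm:plane} is independent of the rest and follows from a Schur test.

\section{Absence and existence of a zero-energy eigenvalue on $\Z^2$}

In this section we prove Theorem~\ref{thm:plane}. We use the coordinates $a=n_1+n_2$, $b=n_1-n_2$, with polar form $(\rho,\theta)$, so that $\rho^2=2|n|^2$. If $u=(-1)^{n_2}U$, then $\Delta u=(-1)^{n_2}\mathcal DU$, where
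\[
\mathcal DU(a,b)=U(a+1,b+1)+U(a-1,b-1)-U(a+1,b-1)-U(a-1,b+1).
\]
For a smooth function $U$, this is the integral of $\partial_a\partial_bU$ over the square of side $2$ centered at $(a,b)$.

\subsection{Two homogeneous solutions}

The numerator in \eqref{eq:Astar} is at least $\frac34\int|h'|^2$, and $|h|^2\le C\sin2\theta\int|h'|^2$. Hence $A_*>0$. By weak compactness and dominated convergence there is a minimizer $h\ge0$. It solves
\[
-h''-h=A_*h/\sin2\theta,
\]
so it is concave and positive in $(0,\pi/2)$. The equation gives $h''=O((\sin2\theta)^{-1/2})$, hence $h\in C^1[0,\pi/2]$, and then $h\in C^2[0,\pi/2]$. Thus $h/\sin2\theta$ is $C^1$ on $[0,\pi/2]$, and it is strictly positive there by concavity.

In the quadrant $a,b>0$ put
\[
\Psi=\rho h(\theta),\qquad \Phi=\frac{\Psi}{ab}=\frac{2h(\theta)}{\rho\sin2\theta}.
\]
Then $\Psi$ vanishes on the axes, $\Phi\asymp\rho^{-1}$, and $\nabla\Phi=O(\rho^{-2})$. We have $\partial_a\partial_b\Psi=-\rho^{-1}\sin\theta\cos\theta\,(h''+h)$. Euler's identity $a\partial_a\Psi+b\partial_b\Psi=\Psi$ gives $\partial_a\partial_b\Phi=(ab)^{-1}\partial_a\partial_b\Psi$. Therefore
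\begin{equation}\label{eq:PhiPsi}
\partial_a\partial_b\Psi=\frac{A_*}{2\rho^2}\Psi,\qquad
\partial_a\partial_b\Phi=\frac{A_*}{2\rho^2}\Phi .
\end{equation}
On a square of side $2$, the function $\Phi/\rho^2$ varies by a factor $1+O(\rho^{-1})$, and the mean of $ab$ is its value at the center. So, uniformly for $a,b\ge2$,
\begin{equation}\label{eq:DPhi}
0<\mathcal D\Phi=(2A_*+o(1))\rho^{-2}\Phi,\qquad
0<\mathcal D\Psi=(2A_*+o(1))\rho^{-2}\Psi\qquad(\rho\to\infty).
\end{equation}

\subsection{Absence}

Let $\mathcal DU=-VU$ with $U\in\ell^2$. Choose $A$ and $\gamma<1$ with $[V]_2<A<\gamma A_*$. Move the origin of the $(a,b)$-plane to $(N,-2)$, with $N$ large and even, and let $Q$ be the set of lattice points with $a,b\ge2$ in the new coordinates. On $Q$,
\[
|V|\le \mathcal V:=\frac{2A}{(a+N)^2+(b-2)^2},\qquad
\mathcal V\Phi\le\gamma\mathcal D\Phi,\qquad \mathcal V\Psi\le\gamma\mathcal D\Psi .
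\]
The last two inequalities follow from \eqref{eq:DPhi} outside a finite set that is independent of $N$, and they hold on that set once $N$ is large.

For functions on $Q$ define $Tf(a,b)=\sum_{i,j\ge0}f(a+1+2i,b+1+2j)$. Since $U$ and $\Phi$ tend to zero, telescoping gives $|U|\le T(\mathcal V|U|)$ and $T(\mathcal V\Phi)\le\gamma\Phi$. The squares that contribute to the transposed sum $T^*(\mathcal D\Psi)(a,b)$ do not overlap and lie in $[0,a]\times[0,b]$. Hence
\[
T^*(\mathcal V\Psi)(a,b)\le\gamma\int_0^a\!\!\int_0^b\partial_a\partial_b\Psi=\gamma\Psi(a,b).
\]
By Cauchy--Schwarz, $|U|^2\le\gamma\Phi\,T(\mathcal V|U|^2/\Phi)$. Multiplying by $\mathcal V\Psi/\Phi$ and summing, we get
\[
\sum_Q\mathcal V\frac\Psi\Phi|U|^2\le\gamma^2\sum_Q\mathcal V\frac\Psi\Phi|U|^2 .
\]
The sum is finite because $\mathcal V\Psi/\Phi=ab\mathcal V$ is bounded. So $U=0$ on $Q$. The same argument applies after each of the eight symmetries of the square, and thus $u$ has finite support. If $u\ne0$, choose $n$ in the support with $n_1$ maximal. The equation at $n+e_1$ gives $u(n)=0$, a contradiction.

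\subsection{Existence}

In the original coordinates put $U=\Phi(|a|,|b|)/\log\rho$ for $\rho\ge2$, and $U=1$ otherwise. Then $U>0$ and $U\in\ell^2$. Off the axes, \eqref{eq:PhiPsi} and the bounds on $\Phi$ give
\[
|\partial_a\partial_bU|=(A_*/2+o(1))\rho^{-2}U .
\]
Since $U$ is continuous across the axes, the integral formula for $\mathcal DU$ also holds on distant squares that meet an axis: cut the square along the axis. Hence $V=-\mathcal DU/U$ is real, has $0$ as an eigenvalue, and satisfies $[V]_2\le A_*$. The absence statement forces equality. \qed

\section{Existence of eigenvalues in $(-2d,2d)$}

In each construction we find a nowhere vanishing $u\in\ell^2$ and set $V=-Pu/u$.

\subsection{Proof of Proposition~\ref{prop:real}}

If $\lambda$ is critical, write $\lambda=2\sum_{j}\epsilon_j$ with $\epsilon_j=\pm1$, and take $u=\jb n^{-d}\prod_j\epsilon_j^{n_j}$. Then $Pu/u$ is a signed sum of second differences of $\jb n^{-d}$, divided by $\jb n^{-d}$. It is therefore $O(\jb n^{-2})$.

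If $\lambda$ is regular, use \eqref{eq:vertex} and choose $\theta$ so that $q_m=\sin(\kappa m+\theta)$ never vanishes on $\Z$. Let $S(m)$ be the sum of $q_l^2q_{l+1}^2$ over the edges $\{l,l+1\}$ between $0$ and $m$. By \cite[Section~5]{GL}, $S(m)=c|m|+O(1)$ with $c>0$. Put
\[
F=1+S(n_1)+\sum_{j\ge2}|n_j|,\qquad u=F^{-d}q_{n_1}\prod_{j\ge2}\epsilon_j^{n_j}.
\]
Then
\[
\frac{Pu}{u}=\sum_\pm\frac{q_{n_1\pm1}}{q_{n_1}}\Bigl(\frac{F(n)^d}{F(n\pm e_1)^d}-1\Bigr)+O(F^{-1})=O(F^{-1}),
\]
because the term in parentheses is $O(q_{n_1}^2/F)$. \qed

\subsection{A profile without zeros}

Let $M(a,b,\cdot)$ be Kummer's function. We use the identity $M'(a,b,\cdot)=\frac abM(a+1,b+1,\cdot)$ and the expansion \cite[\S13.7]{DLMF}
\begin{equation}\label{eq:kummer}
M(a,b,-Z)=\frac{\Gamma(b)}{\Gamma(b-a)}Z^{-a}\bigl(1+O(|Z|^{-1})\bigr)+O\bigl(e^{-\re Z}|Z|^{\re a-b}\bigr).
\end{equation}
It holds for $\re Z\ge0$, $|Z|\ge1$, locally uniformly in $a$ for $0<\re a<b$. For $\frac18\le\alpha<\frac14$, $\re\tau>0$ and $y\in\R$, set
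\[
f(\tau,y)=\tau^{-\alpha}M\Bigl(\alpha,\frac12,-\frac{y^2}{4\tau}\Bigr),\qquad \vartheta=\frac12-2\alpha>0 .
\]
Kummer's equation says that $\partial_\tau f=\partial_y^2f$.

\begin{lemma}\label{lem:profile}
Let $w=\re\tau\geq1$. With constants locally uniform in $\alpha$,
\begin{align}
|f|&\asymp(|\tau|+y^2)^{-\alpha},&
|\partial_\tau^l\partial_y^mf|&\le C_{l,m}w^{-l-m/2}|f|,\label{eq:f1}\\
|\partial_\tau f|&\le Cw^{-1}(w/|\tau|)^{\vartheta}|f|,&
|\partial_\alpha f|&\le C\log(2+|\tau|+y^2)|f|.\label{eq:f2}
\end{align}
\end{lemma}

\begin{proof}
We first show that $M(\alpha,\frac12,-Z)\ne0$ for $\re Z\geq0$. For this purpose allow any $\tau\neq0$ with $\re\tau\ge0$. The even function $G(y)=e^{y^2/(8\tau)}f(\tau,y)$ satisfies $G(0)\neq0$ and
\[
\tau G''=\Bigl(\frac{y^2}{16\tau}+\frac14-\alpha\Bigr)G .
\]
Suppose $G(y_0)=0$ with $y_0>0$. Multiply by $\overline G$, integrate over $[0,y_0]$, and take real parts. The left side is $-\re\tau\int|G'|^2\le0$, while the right side is positive. So there is no such zero.

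Since $\alpha-\frac12<-\alpha$, \eqref{eq:kummer} now gives $|M(\alpha,\frac12,-Z)|\asymp(1+|Z|)^{-\alpha}$ for $\re Z\geq0$. This is the first bound. Cauchy's estimate on a disc of radius $w/2$ bounds the $\tau$-derivatives, and hence the $y$-derivatives of even order. Interpolation on $y$-intervals of length $\sqrt w$ bounds those of odd order.

For $Z=y^2/(4\tau)$ we have $\re Z=|Z|w/|\tau|$. Applying \eqref{eq:kummer} to $M'$, we get
\[
|\tau\partial_\tau f/f|\le C\bigl(1+|Z|^{1-\vartheta}e^{-\re Z}\bigr)\le C(|\tau|/w)^{1-\vartheta}.
\]
The last bound follows from \eqref{eq:kummer} and Cauchy's estimate in $\alpha$, on a disc of radius $c/\log(2+|Z|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

Use \eqref{eq:vertex} and put $v=2\sin\kappa=2A(\lambda)$. For $x\in\R^d$ let
\[
r=\jb x,\qquad w=r^{2/3},\qquad \tau_j=w+i\epsilon_jx_1/v,\qquad \beta=\tfrac12+d\vartheta,
\]
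and define
\[
F(x)=r^{-\beta}\prod_{j\ge2}f(\tau_j,x_j),\qquad
u_\alpha(n)=F(n)\,e^{i\kappa n_1}\prod_{j\ge2}\epsilon_j^{n_j}.
\]
By \eqref{eq:f1}, the values of $|F|$ at points within distance $1$ are comparable. Also, each $x_1$-derivative of $F$ gains a factor $r^{-2/3}$. For $j\geq2$, an $x_j$-derivative gains $r^{-1/3}$ if it falls on the second argument of $f(\tau_j,x_j)$, and $r^{-1}$ otherwise. In particular $\partial_1^2F$ and $\partial_j^4F$ are $O(r^{-4/3}|F|)$. Taylor's formula gives
\[
\frac{Pu_\alpha}{u_\alpha}=iv\frac{\partial_1F}{F}+\sum_{j\ge2}\epsilon_j\frac{\partial_j^2F}{F}+O(r^{-4/3}),
\]
where
\[
\frac{\partial_1F}F=-\frac{\beta x_1}{r^2}+\sum_{j\geq2}\Bigl(\frac{i\epsilon_j}v+\partial_1w\Bigr)\frac{\partial_\tau f}{f}(\tau_j,x_j),
\qquad
\frac{\partial_j^2F}{F}=\frac{\partial_y^2f}{f}(\tau_j,x_j)+O(r^{-4/3}).
\]
The terms containing the factor $\epsilon_j$ cancel, since $\partial_\tau f=\partial_y^2f$. By \eqref{eq:f2} and $|\tau_j|\geq|x_1|/v$,
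\[
|\partial_1w\,\partial_\tau f/f|\le C|x_1|r^{-2}(w/|\tau_j|)^\vartheta\le Cr^{-1-\vartheta/3}.
\]
With $r=\jb n$, and constants locally uniform in $\alpha$, we conclude that
\begin{gather}
r|Pu_\alpha|\le(v\beta+Cr^{-\vartheta/3})|u_\alpha|,\qquad
|\partial_\alpha u_\alpha|\le C\log(2+r)|u_\alpha|,\label{eq:ua1}\\
|u_\alpha|^2\le Cr^{-2\beta}\prod_{j\ge2}\jb{n_j}^{-1+2\vartheta}\le Cr^{-1-2\vartheta}\prod_{j\ge2}\jb{n_j}^{-1}.\label{eq:ua2}
\end{gather}
The right side of \eqref{eq:ua2} is summable over $\Z^d$. Moreover $v\beta\to A(\lambda)$ as $\alpha\uparrow\frac14$.

To reach equality we let $\alpha$ vary slowly. Fix a sequence $\alpha_i\uparrow\frac14$ with $\alpha_1=\frac18$, and radii $3\le r_1<r_2<\cdots$ to be chosen. Let $\alpha(r)=\alpha_1$ for $r\le r_1$. On $[r_i,r_{i+1}]$, let $\alpha(r)$ go from $\alpha_i$ to $\alpha_{i+1}$ linearly in $\log\log r$. Set $u(n)=u_{\alpha(\jb n)}(n)$, and for $i\geq2$ let
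\[
\delta_i=\sup_{l\ge i-1}(\log\log r_{l+1}-\log\log r_l)^{-1},
\]
which we require to be at most $1$. If $r=\jb n\in[r_i,r_{i+1}]$, then $\alpha$ changes by at most $C\delta_i/(r\log r)$ between $n$ and its neighbors. So \eqref{eq:ua1} gives
\[
r|Pu(n)|/|u(n)|\le v\beta(\alpha_i)+C_i\bigl(r_i^{-\vartheta(\alpha_{i+1})/3}+\delta_i\bigr),
\]
where $C_i$ does not depend on the radii. If the radii grow fast enough, the right side tends to $A(\lambda)$, and \eqref{eq:ua2} gives $\sum_{r_i\le\jb n\le r_{i+1}}|u|^2\le2^{-i}$. Thus $u\in\ell^2$ and $[V]_1\le A(\lambda)$. Equality follows from Theorem~\ref{thm:reg}, whose proof does not use this section. \qed

\section{Carleman estimates}

\subsection{Quantization}

Let $L\ge1$ and $R(x)=(L^2+|x|^2)^{1/2}$. A \emph{weight} $m$ is a positive constant times a real power of $R$. We write $a\in S(m)$ if
\[
a(x,\xi)=\sum_{g\in\Z^d,\ |g|\le C}a_g(x)e^{ig\cdot\xi},\qquad |\partial^\beta a_g|\le C_\beta mR^{-|\beta|}\quad\text{for all }\beta .
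\]
When $a$, $m$ and $L$ depend on parameters, the constants are required to be uniform. The constants in this subsection are then uniform too. The Weyl quantization of $a$ is
\[
\Op(a)v(n)=\sum_ga_g(n+g/2)\,v(n+g).
\]
It satisfies $\Op(a)^*=\Op(\bar a)$, $\norm{\Op(a)v}\le C\norm{mv}$, and $|\ip{\Op(a)v}v|\le C\norm{m^{1/2}v}^2$. The symbol of $\Op(a)\Op(b)$ is
\[
\sum_{g,h}a_g(x-h/2)\,b_h(x+g/2)\,e^{i(g+h)\cdot\xi}.
\]
Put $\{a,b\}=\partial_\xi a\cdot\partial_xb-\partial_xa\cdot\partial_\xi b$. For $a\in S(m)$ and $b\in S(m')$, Taylor's formula gives
\begin{equation}\label{eq:calculus}
\begin{aligned}
\Op(a)\Op(b)&\in\Op\bigl(ab+\tfrac1{2i}\{a,b\}+S(mm'R^{-2})\bigr),\\
i[\Op(a),\Op(b)]&\in\Op\bigl(\{a,b\}+S(mm'R^{-3})\bigr).
\end{aligned}
\end{equation}
In the second line the terms of even order cancel.

\begin{lemma}\label{lem:FP}
If $0\le a\in S(m)$, then $\ip{\Op(a)v}v\ge-C\norm{m^{1/2}R^{-1}v}^2$ for all finitely supported $v$.
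\end{lemma}

\begin{proof}
We use the Fefferman--Phong inequality \cite{FP} in the form \cite[Theorem~18.6.8]{Hor}. For a $\sigma$-temperate metric $G$ with Planck function $h\le1$, it states that the Weyl quantization of a nonnegative symbol in $S(h^{-2},G)$ is bounded below on $L^2(\R^d)$. The bound depends only on the structure constants of $G$ and on seminorms of the symbol. Since $R\geq1$ and $|\nabla R|\le1$, the metric $R^{-2}dx^2+d\xi^2$ is admissible uniformly in $L$, with $h=R^{-1}$.

The Weyl quantization on $\R^d$ is given by the same formula as $\Op$. Test it on $\sum_nv(n)t^{-d/2}\psi((x-n)/t)$, with $\psi\in C_c^\infty$ of norm one, and let $t\to0$. This proves the lemma for $m=R^2$. In general put $\rho=Rm^{-1/2}$. By \eqref{eq:calculus}, $\rho\Op(a)\rho\in\Op(\rho^2a+S(1))$, which reduces the claim to that case.
\end{proof}

Let $\phi(x)$ be real, with $\nabla\phi\in S(\gamma)$ for a bounded weight $\gamma$. Define real symbols $q\in S(1)$ and $s\in S(\gamma)$ by
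\[
q+is=p(\zeta),\qquad \zeta=\xi+i\nabla\phi(x).
\]
The exact symbol of $e^\phi Pe^{-\phi}$ is obtained by replacing $\partial_j\phi(x)$ with $\phi(x+e_j/2)-\phi(x-e_j/2)$. This and the chain rule give
\begin{equation}\label{eq:conj}
e^\phi Pe^{-\phi}\in\Op\bigl(q+is+S(\gamma R^{-2})\bigr),\qquad
\{q,s\}=\overline{\nabla p(\zeta)}\cdot\phi''(x)\nabla p(\zeta).
\end{equation}
The operators $\mathcal Q=\Op(q)+W$ and $\mathcal S=\Op(s)$ are bounded and self-adjoint, so
\begin{equation}\label{eq:square}
\norm{(\mathcal Q+i\mathcal S)v}^2=\norm{\mathcal Qv}^2+\norm{\mathcal Sv}^2+\ip{i[\mathcal Q,\mathcal S]v}v .
\end{equation}

\subsection{Positivity of symbols}

Write $c_j=\cos\xi_j$ and $z_j=\sin\xi_j$.

\begin{lemma}\label{lem:trig}
There is $M_0\geq1$ such that, for all $\xi\in\T^d$ and $\sigma\in[-1,1]$,
\[
E:=|z|^2+\sigma p+M_0p^2\ge\frac12\sum_j(1-\sigma c_j)z_j^2 .
\]
\end{lemma}

\begin{proof}
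Both sides are affine in $\sigma$, so let $\sigma=\pm1$. We must show that $h+\sigma p+M_0p^2\ge0$, where $h=\frac12\sum(1+\sigma c_j)z_j^2\geq0$. Note that $h=0$ only if $z=0$.

Near a point with $z=0$ and $p=0$, put $t_j=2(1-|c_j|)$. Let $T_\pm$ be the sum of the $t_j$ with $\pm\sigma c_j>0$. Then $\sigma p=T_--T_+$ and
\[
h\ge\sum_{\sigma c_j>0}t_j(1-t_j/4)^2\ge T_+-T_+^2/2 .
\]
Hence $h+\sigma p\ge T_--T_+^2/2\ge T_--T_-^2-p^2\ge-p^2$ near that point. Outside open neighborhoods of these points, $p$ does not vanish on the compact set where $h+\sigma p\le0$. So a large $M_0$ works there.
\end{proof}

For the proof of Theorem~\ref{thm:carleman}, let $B\geq1$, $k\ge4$, $L=Bk$ and $\phi=k\log R$. Put
\[
\omega=\frac xR,\qquad\gamma=\frac kR\le\frac1B,\qquad\mu=\frac k{R^2}=\frac{\gamma^2}k .
\]
Then $\nabla\phi=\gamma\omega$ and $\phi''=\mu(I-2\omega\otimes\omega)$. From now on we take
\[
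\sigma=\sum_jc_j\omega_j^2,\qquad \Lambda=|\omega|^2-\sigma^2\ge|\omega|^2(1-|\omega|^2)\geq0 .
\]
With $M=8(M_0+1)$, define $g,b\in S(\mu)$ and $X_j,Y_j\in S(\mu^{1/2})$ by
\begin{gather*}
g=\mu(2\sigma+Mq),\qquad b=\{q,s\}+\frac4ks^2+2qg-g^2,\\
X_j=\tfrac12\sqrt{3\mu}\,(1-\sigma c_j)z_j,\qquad Y_j=\sqrt{3\mu}\,\gamma\,(c_j-\sigma)\omega_j .
\end{gather*}

\begin{proposition}\label{prop:symbol}
For $B$ and $k$ large enough, the following hold.

\textup{(i)} If $\lambda$ is regular, then $b\ge c\mu$, with $c>0$ independent of $k$.

\textup{(ii)} If $\lambda$ is critical, then for $|x|\geq L$,
\[
b_1:=b-\sum_j\bigl(X_j^2+Y_j^2-\{X_j,Y_j\}\bigr)\ge\tfrac12\mu^2 .
\]
\end{proposition}

\begin{proof}
Constants in this proof are independent of $B$ and $k$. By \eqref{eq:conj},
\[
\{q,s\}=4\mu\Bigl(\sum_j|\sin\zeta_j|^2-2\Bigl|\sum_j\omega_j\sin\zeta_j\Bigr|^2\Bigr).
\]
Since $\sin\zeta_j=z_j\cosh(\gamma\omega_j)+ic_j\sinh(\gamma\omega_j)$ and $s=-2\sum z_j\sinh(\gamma\omega_j)$, we have
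\begin{gather*}
\sum_j|\sin\zeta_j|^2\ge|z|^2+\gamma^2|\omega|^2,\\
\re\sum_j\omega_j\sin\zeta_j=-\frac s{2\gamma}+O(\gamma^2),\qquad
\im\sum_j\omega_j\sin\zeta_j=\gamma\sigma+O(\gamma^3).
\end{gather*}
Therefore
\[
\{q,s\}+\frac4ks^2\ge4\mu\bigl(|z|^2+\gamma^2|\omega|^2-2\gamma^2\sigma^2-C\gamma^4\bigr).
\]
Next, $g^2\le5\mu^2(1+M^2q^2)$, and $5M\mu\le1$ for large $k$. Thus
\[
2qg-g^2\ge4\mu\sigma q+M\mu q^2-5\mu^2.
\]
Finally $q=p(\xi)+\gamma^2\sigma+O(\gamma^4)$, so $q^2\ge\frac12p^2-C\gamma^4$. Adding these bounds gives
\begin{equation}\label{eq:b}
b\ge4\mu\bigl(E+p^2+\gamma^2\Lambda-C\gamma^4\bigr)-5\mu^2 .
\end{equation}
The nonnegative function $E+p^2$ of $(\xi,\sigma)$ vanishes only if $p=0$ and $z=0$. For regular $\lambda$ it therefore has a positive minimum. Since $\mu\le\gamma^2\le B^{-2}$, this proves (i).

For (ii), Lemma~\ref{lem:trig} and $0\le1-\sigma c_j\le2$ give $\sum X_j^2\le3\mu E$. Also
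\begin{equation}\label{eq:Lambda}
\sum_j(c_j-\sigma)^2\omega_j^2=\sum_jc_j^2\omega_j^2-2\sigma^2+\sigma^2|\omega|^2\le\Lambda,
\end{equation}
so $\sum Y_j^2\le3\mu\gamma^2\Lambda$. The $\xi$-derivatives of $c_j$ and $\sigma$ are $O(|z|)$, and $Y_j=\sqrt3\mu^{3/2}(c_j-\sigma)x_j$. Hence
\begin{align*}
\partial_{\xi_i}X_j&=\tfrac12\sqrt{3\mu}\,\bigl(\delta_{ij}(c_j-\sigma)+O(|z|^2)\bigr),&
\partial_xX_j&=O(\mu^{1/2}R^{-1}|z|),\\
\partial_{x_i}Y_j&=\sqrt3\mu^{3/2}\bigl(\delta_{ij}(c_j-\sigma)+O(|\omega_j|)\bigr),&
\partial_\xi Y_j&=O(\mu^{1/2}\gamma|z|).
\end{align*}
Combining this with \eqref{eq:b} and \eqref{eq:Lambda}, we obtain
\begin{gather*}
b_1\ge\mu\bigl(E+p^2+\gamma^2\Lambda-C\gamma^4\bigr)+\mu^2\Theta,\\
\Theta:=\frac32\sum_j(c_j-\sigma)^2-5-C\sqrt\Lambda-C|z|^2 .
\end{gather*}
Let $|x|\ge L$. Then $|\omega|^2\ge\frac12$, so $B^2\gamma^2=1-|\omega|^2\le2\Lambda$. It follows that $1-\sigma^2\le3\Lambda$, and that $C\gamma^4\le\frac12\gamma^2\Lambda$ for large $B$. Since $k\mu=\gamma^2\leq1$,
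\[
b_1\ge\mu^2\Bigl(\frac k2(E+p^2+\Lambda)+\Theta\Bigr).
\]
As $E+p^2+\Lambda\to0$, we have $z\to0$ and $\sigma^2\to1$, and $(c_j)$ approaches the set of sign vectors $\epsilon$ with $2\sum\epsilon_j=\lambda$. Both signs occur in such a vector, because $|\lambda|<2d$. Thus $\sum(c_j-\sigma)^2\ge4-o(1)$ and $\Theta\ge1-o(1)$.

So there is $\delta>0$, independent of $k$, such that $\Theta\ge\frac12$ when $E+p^2+\Lambda\le\delta$. In the remaining region $k\delta/2+\Theta\ge\frac12$ for large $k$, since $\Theta$ is bounded.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:carleman}}

Fix $B$ as in Proposition~\ref{prop:symbol}. Let $v=R^kf$, and let $v_0$ be the restriction of $v$ to $|n|\le2L$. In \eqref{eq:square} we use
\[
\norm{\mathcal Qv}^2\ge2\re\ip{\mathcal Qv}{\Op(g)v}-\norm{\Op(g)v}^2,\qquad
\norm{\mathcal Sv}^2\ge\frac4k\norm{\mathcal Sv}^2 .
\]
All remainders from \eqref{eq:calculus} lie in $S(\mu R^{-2})$, because $\gamma R^{-3}=k^{-1}\gamma^2R^{-2}=\mu R^{-2}$. Note also that $\mu R^{-2}=\mu^2/k$. Therefore
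\begin{equation}\label{eq:lower}
\norm{(\mathcal Q+i\mathcal S)v}^2\ge\ip{\Op(b)v}v-\frac Ck\norm{\mu v}^2+\ip{i[W,\mathcal S]v}v+2\re\ip{Wv}{\Op(g)v}.
\end{equation}

Suppose $\lambda$ is regular. By \eqref{eq:W}, the last two terms are bounded in absolute value by $o(1)\norm{\mu^{1/2}v}^2+C\norm{v_0}^2$ as $k\to\infty$. Lemma~\ref{lem:FP}, applied to $b-c\mu$, gives for large $k$
\begin{equation}\label{eq:conjugated}
\norm{\mu^{\nu/2}v}\le C\norm{(\mathcal Q+i\mathcal S)v}+C\norm{v_0}
\end{equation}
with $\nu=1$.

Suppose $\lambda$ is critical, so that $W=0$. Expanding $\norm{\Op(X_j-iY_j)v}^2\ge0$ by \eqref{eq:calculus}, we get
\[
\ip{\Op(X_j^2+Y_j^2-\{X_j,Y_j\})v}v\ge-\frac Ck\norm{\mu v}^2 .
\]
Let $\chi\geq0$ be smooth, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. By Proposition~\ref{prop:symbol}, the symbol $b_1-\frac12\mu^2+C\mu\chi(x/L)\in S(\mu)$ is nonnegative for a suitable $C$. Lemma~\ref{lem:FP} then gives
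\[
\ip{\Op(b)v}v\ge\Bigl(\frac12-\frac Ck\Bigr)\norm{\mu v}^2-C\norm{v_0}^2 .
\]
With \eqref{eq:lower}, this proves \eqref{eq:conjugated} for $\nu=2$ and large $k$.

In both cases, \eqref{eq:conj} shows that $(\mathcal Q+i\mathcal S)v$ differs from $R^kH_0f$ by at most $C\norm{\mu R^{-1}v}\le CL^{-1}\norm{\mu^{\nu/2}v}$ in norm. This error is absorbed for large $k$. Since $\norm{v_0}\le(3L)^k\norm f$, we obtain \eqref{eq:carleman}. \qed

\subsection{Weighted estimates}

We now turn to weights of a fixed polynomial order. Put
\[
\norm f_t=\norm{\jb n^tf},\qquad Df=\bigl(f(\cdot+e_j)-f(\cdot-e_j)\bigr)_{j=1}^d,\qquad
N_t(f)=\norm f_t+\norm{Df}_{t+\nu-1}.
\]

\begin{proposition}\label{prop:weighted}
There is $c_d>0$ with the following property. Let $0<A<A(\lambda)$ if $\lambda$ is regular, and let $A=c_d$ if $\lambda$ is critical. For all $t\ge-1$ and all finitely supported $f$,
\begin{align}
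A\norm f_t&\le\norm{H_0f}_{t+\nu}+C_t\norm f,\label{eq:wa}\\
N_t(f)&\le K_t\norm{H_0f}_{t+\nu}+C_t\norm f,\label{eq:wb}
\end{align}
where $K_t$ is bounded on bounded sets of $t$.
\end{proposition}

The critical case needs a division lemma.

\begin{lemma}\label{lem:division}
Let $|\lambda|<2d$, $t\ge0$ and $G\in C^\infty(\T^d)$. With $K_t$ bounded on bounded sets,
\[
\norm G_{H^t}\le K_t\norm{G\sin\xi_1}_{H^{t+1}},\qquad
\norm{G\nabla p}_{H^t}\le K_t\norm{pG}_{H^{t+1}} .
\]
\end{lemma}

\begin{proof}
We first prove two inequalities for Schwartz functions $F$ on $\R^d$. For a unit vector $e$ we have $\partial_e\bigl((e\cdot x)\jb x^{2t}\bigr)\ge\jb x^{2t}$. Integration by parts gives Hardy's inequality
\begin{equation}\label{eq:hardy}
\norm{\jb x^tF}_{L^2}\le2\norm{\jb x^{t+1}\partial_eF}_{L^2}.
\end{equation}
Let $J$ be a diagonal matrix with entries $\pm1$, not all equal, and let $\Box=\nabla\cdot J\nabla$. We claim that
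\begin{equation}\label{eq:wave}
\norm{\jb x^t\nabla F}_{L^2}\le K_t\norm{\jb x^{t+1}\Box F}_{L^2}.
\end{equation}
For $d=2$ this follows from \eqref{eq:hardy}, since $\Box=\pm(\partial_1+\partial_2)(\partial_1-\partial_2)$.

Let $d\ge3$, and let $\eta$ be a unit vector with $\eta\cdot J\eta=0$. Put $X=J\eta\cdot\nabla$ and $\rho(y)=y\jb y^{2t}$. Since $X$ annihilates $\rho(\eta\cdot x)$, integration by parts gives
\[
\re\int\rho(\eta\cdot x)\,\Box F\,\overline{XF}=-\int\rho'(\eta\cdot x)|XF|^2 .
\]
Hence $\norm{\jb{\eta\cdot x}^tXF}_{L^2}\le\norm{\jb x^{t+1}\Box F}_{L^2}$. For $d\geq3$ the null cone of $J$ is not contained in a finite union of hyperplanes. We can therefore choose $2d-1$ unit null vectors, any $d$ of which are independent. No two hyperplanes cover them. By compactness there is $c>0$ such that, for all $x\in\R^d$ and $y\in\C^d$, one of these vectors satisfies both $|\eta\cdot x|\ge c|x|$ and $|J\eta\cdot y|\ge c|y|$. Summing over them proves \eqref{eq:wave}.

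Smooth cutoffs and changes of coordinates are bounded on $H^t$, locally uniformly in $t$. So it suffices to prove the lemma for $G$ with small support. The Fourier transform of \eqref{eq:hardy} says that division by a coordinate function costs one derivative. This proves the first inequality. It also proves the second, except near points $\xi^0$ where $p=0$ and $\nabla p=0$. There we use the coordinates $y_j=2\sin((\xi_j-\xi_j^0)/2)$. In them $p=-\sum_jy_j^2\cos\xi_j^0$ is an indefinite quadratic form, and $\partial_{\xi_j}p$ is a smooth multiple of $y_j$. The Fourier transform of \eqref{eq:wave} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weighted}]
Let $\lambda$ be critical. Applying Lemma~\ref{lem:division} to $\widehat f$ gives $\norm{Df}_{t+1}\le K_t\norm{Pf}_{t+2}$ for $t\geq-1$, and $\norm f_t\le K_t\norm{Df}_{t+1}$ for $t\ge0$. For $t<0$ we have $\norm f_t\le\norm f$. This proves \eqref{eq:wb}, and it proves \eqref{eq:wa} for $t\le k_0$ with a single constant $A>0$.

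For $t>k_0$, use \eqref{eq:carleman} with $k=t+2$. We have $R\ge\jb n$ everywhere, and $R^k\le2\jb n^k$ outside a finite set depending on $k$. Thus $k\norm f_t\le2C\norm{Pf}_{t+2}+C_t\norm f$, with $C$ independent of $t$. There are finitely many critical energies, so one constant $c_d$ serves for all.

Let $\lambda$ be regular. Then \eqref{eq:wb} follows from \eqref{eq:wa}, and \eqref{eq:wa} is trivial for $t\le0$. Let $t>0$ and $A<A_1<A(\lambda)$. By \eqref{eq:velocity} and compactness, there is $M$ such that $2Mp^2+\frac14|\nabla p|^2\ge A_1^2$ on $\T^d$. We use the calculus with $L=1$ and the multiplier
\[
a=\jb x^{2t}\Bigl(Mp+\frac i2\,x\cdot\nabla p\Bigr).
\]
By \eqref{eq:calculus} and \eqref{eq:W},
\begin{align*}
\norm{H_0f}_{t+1}^2&\ge2\re\ip{H_0f}{\Op(a)f}-\norm{\Op(a)f}_{-t-1}^2\\
&\ge\ip{\Op(a_1)f}f-\sum_no(1)\jb n^{2t}|f(n)|^2 .
\end{align*}
Here $o(1)$ is a function of $n$, independent of $f$, that tends to zero, and
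\begin{align*}
a_1&=2M\jb x^{2t}p^2+\tfrac12\{p,\jb x^{2t}x\cdot\nabla p\}-\tfrac14\jb x^{2t-2}(x\cdot\nabla p)^2\\
&=\jb x^{2t}\Bigl(2Mp^2+\tfrac12|\nabla p|^2+\bigl(t-\tfrac14\bigr)\jb x^{-2}(x\cdot\nabla p)^2\Bigr)\ge A_1^2\jb x^{2t}.
\end{align*}
Lemma~\ref{lem:FP} gives $\norm{H_0f}_{t+1}^2\ge\sum_n(A_1^2-o(1))\jb n^{2t}|f(n)|^2$, which implies \eqref{eq:wa}.
\end{proof}

\section{Absence of eigenvalues in $(-2d,2d)$}

\subsection{Exponential decay of eigenfunctions}

\begin{proposition}\label{prop:decay}
Under the hypotheses of Theorem~\ref{thm:crit} or Theorem~\ref{thm:reg}, every $u\in\ell^2$ with $H_0u=-Vu$ satisfies $e^{a|n|}u\in\ell^2$ for some $a>0$.
\end{proposition}

\begin{proof}
First, \eqref{eq:wa} and \eqref{eq:wb} extend to all $f\in\ell^2$ with $N_t(f)<\infty$. To see this, apply them to $\chi(n/N)f$, with $\chi$ a smooth cutoff as above and $\chi\leq1$. The commutator $[P,\chi(\cdot/N)]f$ is supported where $|n|\asymp N$, and is bounded by
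\[
CN^{-1}|Df(n)|+CN^{-2}\sum_{|e|=1}|f(n+e)|.
\]
It therefore tends to zero in $\norm\cdot_{t+\nu}$, and Fatou's lemma gives the extension.

Next we show that $N_t(u)<\infty$ for all $t$. This is clear for $t=-1$. Choose $A'$ and $A$ with $[V]_\nu<A'<A$, where $A$ is as in Proposition~\ref{prop:weighted}. Fix $T>0$, and let $\tau\in(0,1)$ be small in terms of $T$. Suppose that $-1+\tau\leq t\le T$ and $N_{t-\tau}(u)<\infty$. For $0<\delta\le1$ put
\[
\psi=\log(1+\delta\jb x),\qquad f=e^{-\tau\psi}u .
\]
Then $N_t(f)<\infty$, and
\[
H_0f(n)=-V(n)f(n)+\sum_{|e|=1}\bigl(1-e^{\tau(\psi(n+e)-\psi(n))}\bigr)f(n+e).
\]
Uniformly in $\delta$, the coefficient in the sum is $-\tau e\cdot\nabla\psi(n)+O(\tau\jb n^{-2})$, and $|\nabla\psi(n)|\le\jb n^{-1}$. Therefore
\begin{align*}
\norm{H_0f}_{t+\nu}&\le A'\norm f_t+C_T\tau N_t(f)+C'\\
&\le(A'/A+C_TK_t\tau)\norm{H_0f}_{t+\nu}+C'',
\end{align*}
where $C'$ and $C''$ do not depend on $\delta$. The first line shows that $\norm{H_0f}_{t+\nu}$ is finite. For small $\tau$, the second line bounds it uniformly in $\delta$. By \eqref{eq:wb} and Fatou's lemma, $N_t(u)<\infty$. Iterating, and recalling that $T$ is arbitrary, we see that $u$ decays faster than every power.

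By truncation, \eqref{eq:carleman} now applies to $u$. For $|n|\ge Bk$ we have $|V|\le CR^{-\nu}$, with $C$ independent of $k$. This part of $R^kVu$ is absorbed by the left side when $k$ is large. The remaining part has norm at most $C(3Bk)^k$. Thus $\norm{R^{k-\nu}u}\le C(3Bk)^k$, and
\[
|u(n)|\le C|n|^\nu(3Bk/|n|)^k\qquad(n\neq0).
\]
For large $|n|$, the choice $k=|n|/(6B)$ gives exponential decay.
\end{proof}

\subsection{The set of decay exponents}

Let $u$, $V$, $W$ and $\lambda$ be as in Theorem~\ref{thm:vanish}. Let $\cE$ be the interior of
\[
\{\eta\in\R^d:e^{\eta\cdot n}u\in\ell^2\}.
\]
It contains $0$, and it is convex by H\"older's inequality. Define also the closed set
\[
\cC=\bigl\{\eta\in\R^d:\ p(\xi+i\eta)=0\text{ and }\nabla p(\xi+i\eta)\in\C\omega\text{ for some }\xi\in\T^d,\ \omega\in\mathbb S^{d-1}\bigr\}.
\]
The next lemma is a lattice version of part of the main theorem of \cite{HS2}. We prove it by applying the radial argument of \cite{HS1} around a point of $\cE$ close to the boundary.

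\begin{lemma}\label{lem:boundary}
We have $\partial\cE\subset\cC$.
\end{lemma}

\begin{proof}
Assume $\partial\cE\neq\emptyset$. Let $\eta_0\in\cE$ and $r=\operatorname{dist}(\eta_0,\partial\cE)$. We claim that the sphere $|\eta-\eta_0|=r$ meets $\cC$. Since $\cC$ is closed, the lemma follows by letting $\eta_0$ approach a boundary point.

Suppose the claim fails. By compactness there is $c>0$ such that, for all $\zeta=\xi+i(\eta_0+r\omega)$ with $\xi\in\T^d$ and $\omega\in\mathbb S^{d-1}$,
\begin{equation}\label{eq:transversal}
r\bigl(|\nabla p(\zeta)|^2-|\omega\cdot\nabla p(\zeta)|^2\bigr)+|p(\zeta)|^2\ge2c .
\end{equation}
For small $\varepsilon\in(0,r)$ and $0<\delta\le1$, put
\[
\phi=\eta_0\cdot x+(r-\varepsilon)\jb x+\frac{2\varepsilon\jb x}{1+\delta\jb x},\qquad v=e^\phi u .
\]
For fixed $\delta$, the function $e^\phi$ is bounded by a constant times a finite sum of exponentials $e^{\eta\cdot x}$ with $|\eta-\eta_0|<r$. So $v\in\ell^2$.

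We use the calculus with $L=1$. Uniformly in $\delta$, we have $\nabla\phi\in S(1)$ and
\[
\nabla\phi=\eta_0+r\frac x{\jb x}+O(\varepsilon),\qquad
\jb x\phi''=r\Bigl(I-\frac{x\otimes x}{\jb x^2}\Bigr)+O(\varepsilon).
\]
Fix $\varepsilon$ small enough. Then \eqref{eq:conj} and \eqref{eq:transversal} give
\[
\{q,s\}+\jb x^{-1}(q^2+s^2)\ge c\jb x^{-1}-C\jb x^{-2}.
\]
By \eqref{eq:square}, \eqref{eq:calculus}, \eqref{eq:W} and Lemma~\ref{lem:FP},
\begin{align*}
\norm{(\mathcal Q+i\mathcal S)v}^2&\ge\norm{\mathcal Qv}_{-1/2}^2+\norm{\mathcal Sv}_{-1/2}^2+\ip{i[\mathcal Q,\mathcal S]v}v\\
&\ge\sum_n(c-o(1))\jb n^{-1}|v(n)|^2,
\end{align*}
where $o(1)\to0$ as $|n|\to\infty$, uniformly in $\delta$. All operators here are bounded, so the inequality is valid for $v\in\ell^2$.

On the other hand, the equation and \eqref{eq:conj} give
\[
\norm{(\mathcal Q+i\mathcal S)v}\le\norm{Vv}+C\norm v_{-2}.
\]
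We have $|V|^2=o(\jb n^{-1})$, and $v$ is bounded on each finite set uniformly in $\delta$. Hence $\norm v_{-1/2}$ is bounded as $\delta\to0$. It follows that $\jb n^{-1/2}e^{\eta_0\cdot n+(r+\varepsilon)\jb n}u\in\ell^2$. So $\cE$ contains the open ball of radius $r+\varepsilon$ about $\eta_0$, which contradicts the definition of $r$.
\end{proof}

Write $\eta=(\eta_1,\eta')$.

\begin{lemma}\label{lem:axis}
Let $a>0$. Every $\eta\in\cC$ sufficiently close to $ae_1$ satisfies
\begin{equation}\label{eq:sheets}
2\sum_j\epsilon_j\cosh\eta_j=\lambda\qquad\text{for some }\epsilon\in\{-1,1\}^d .
\end{equation}
\end{lemma}

\begin{proof}
Take $\xi$ as in the definition of $\cC$, and write $c_j=\cos\xi_j$, $z_j=\sin\xi_j$ and $z=(z_1,z')$. The equation $\im p(\xi+i\eta)=0$ reads $\sum z_j\sinh\eta_j=0$. So $|z_1|\le C|\eta'||z'|$ near $ae_1$. In particular $|c_1|\ge\frac12$ when $\eta'$ is small.

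The real and imaginary parts of $\nabla p(\xi+i\eta)$ are linearly dependent, so
\[
z_jc_1\tanh\eta_1=z_1c_j\tanh\eta_j\qquad(j\ge2).
\]
This gives $|z'|\le C|\eta'||z_1|$. For small $\eta'$ the two inequalities force $z=0$. Then $p(\xi+i\eta)=0$ is \eqref{eq:sheets} with $\epsilon_j=c_j$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:vanish}, \ref{thm:crit} and \ref{thm:reg}}

\begin{proof}[Proof of Theorem~\ref{thm:vanish}]
For $\eta'$ in a small ball about $0$ we have $(0,\eta')\in\cE$. On this ball define
\[
G(\eta')=\sup\{t:(t,\eta')\in\cE\}\in(0,\infty].
\]
Suppose that $a=G(0)$ is finite. Taking midpoints with $(0,-\eta')$ shows that $G\le2a$. So $G$ is a finite concave function. In particular it is continuous, and its graph lies in $\partial\cE$.

By Lemmas~\ref{lem:boundary} and \ref{lem:axis}, every sufficiently small ball about $0$ is covered by the finitely many closed sets on which $(G(\eta'),\eta')$ satisfies \eqref{eq:sheets} with a given $\epsilon$. One of these sets has nonempty interior. There $G$ is smooth and
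\[
\cosh G=\frac{\epsilon_1\lambda}2-\sum_{j\ge2}\epsilon_1\epsilon_j\cosh\eta_j .
\]
The signs $\epsilon_j$ cannot all be equal, since \eqref{eq:sheets} would then give $|\lambda|>2d$. Choose $j$ with $\epsilon_j=-\epsilon_1$. Differentiating twice in $\eta_j$, we get
\[
\sinh G\;\partial_j^2G=\cosh\eta_j-\frac{\cosh G\,\sinh^2\eta_j}{\sinh^2G}.
\]
The right side is positive if the ball is small, because $G$ is close to $a>0$. This contradicts the concavity of $G$.

Hence $G(0)=\infty$, and $v=e^{tn_1}u\in\ell^2$ for every $t>0$. The equation for $u$ becomes
\[
e^tv(n-e_1)=(\lambda-W-V)v(n)-e^{-t}v(n+e_1)-\sum_{j\ge2}\bigl(v(n+e_j)+v(n-e_j)\bigr).
\]
So $e^t\norm v\le C\norm v$, with $C$ independent of $t$. For large $t$ this gives $v=0$, and therefore $u=0$.
\end{proof}

\begin{proof}[Proofs of Theorems~\ref{thm:crit} and \ref{thm:reg}]
By Proposition~\ref{prop:decay}, every $\ell^2$ solution decays exponentially. Since $V=O(|n|^{-1})$, Theorem~\ref{thm:vanish} shows that it is zero.
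\end{proof}

\begin{thebibliography}{99}

\bibitem{Agmon} S. Agmon, \emph{Lower bounds for solutions of Schr\"odinger equations}, J. Analyse Math. \textbf{23} (1970), 1--25.

\bibitem{AIM} K. Ando, H. Isozaki, and H. Morioka, \emph{A remark on the absence of eigenvalues in continuous spectra for discrete Schr\"odinger operators on periodic lattices}, arXiv:2411.03577.

\bibitem{BS} A. Boutet de Monvel and J. Sahbani, \emph{On the spectral properties of discrete Schr\"odinger operators: the multi-dimensional case}, Rev. Math. Phys. \textbf{11} (1999), 1061--1078.

\bibitem{CHY} Y. Chen, S. Huang, and X. Yao, \emph{Resolvent expansions at all spectral thresholds for three-dimensional discrete Schr\"odinger operators}, arXiv:2610.19845.

\bibitem{CLL} J. Chu, W. Liu, and K. Lyu, \emph{Optimal bounds for embedded eigenvalues of one-dimensional discrete Schr\"odinger operators with decaying potentials}, arXiv:2609.03224.

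\bibitem{FP} C. Fefferman and D. H. Phong, \emph{On positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75} (1978), 4673--4674.

\bibitem{FH} R. Froese and I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. \textbf{87} (1982), 429--447.

\bibitem{GL} S. Ganguly and W. Liu, \emph{Sharp decay thresholds for eigenvalues of discrete Schr\"odinger operators on $\Z^2$}, arXiv:2609.15908.

\bibitem{HS1} I. Herbst and E. Skibsted, \emph{Decay of eigenfunctions of elliptic PDE's}, arXiv:1306.6878.

\bibitem{HS2} I. Herbst and E. Skibsted, \emph{Decay of eigenfunctions of elliptic PDE's, II}, arXiv:1504.07128.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, Berlin, 1985.

\bibitem{IM} H. Isozaki and H. Morioka, \emph{A Rellich type theorem for discrete Schr\"odinger operators}, Inverse Probl. Imaging \textbf{8} (2014), 475--489.

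\bibitem{Kato} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. \textbf{12} (1959), 403--425.

\bibitem{Liu21} W. Liu, \emph{Criteria for embedded eigenvalues for discrete Schr\"odinger operators}, Int. Math. Res. Not. IMRN (2021), no.~20, 15803--15832.

\bibitem{Liu22} W. Liu, \emph{Irreducibility of the Fermi variety for discrete periodic Schr\"odinger operators and embedded eigenvalues}, Geom. Funct. Anal. \textbf{32} (2022), 1--30.

\bibitem{LMT} W. Liu, R. Matos, and J. N. Treuer, \emph{Sharp decay rate for eigenfunctions of perturbed periodic Schr\"odinger operators}, Nonlinearity \textbf{38} (2025), 045028.

\bibitem{Man} M.-A. Mandich, \emph{Sub-exponential decay of eigenfunctions for some discrete Schr\"odinger operators}, J. Spectr. Theory \textbf{9} (2019), 21--77.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

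\bibitem{Simon} B. Simon, \emph{On positive eigenvalues of one-body Schr\"odinger operators}, Comm. Pure Appl. Math. \textbf{22} (1969), 531--538.

\end{thebibliography}
\end{document}
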